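\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\im}{{\mathrm i}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}

\allowdisplaybreaks[3]

\title[An asymptotic formula for critical GCD sums]{An asymptotic formula for critical GCD sums\\ from Dyson's integral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma(N)$ be the supremum of
$$
\frac1N\sum_{k,\ell=1}^N\frac{\gcd(n_k,n_\ell)}{\sqrt{n_kn_\ell}}
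$$
over all $N$-tuples of distinct positive integers. It is proved that
$$
\Gamma(N)\sim\frac{e^2}{\pi^2}\,\inf_{0<s<1}sN^s\prod_pC_p(s),
$$
where $C_p(s)$ is the best constant in a one-dimensional convolution inequality attached to the prime $p$. A corresponding formula, with constant $\sqrt2(e/\pi)^{3/2}$, holds for square-free integers. These results sharpen a bound of Aistleitner, Berkes, and Seip and the asymptotic formula for $\log\Gamma(N)$ of de la Bret\`eche and Tenenbaum. The constants arise as limits of spectral norms of averaged GCD matrices, and they are computed by means of a version of Dyson's circular integral with negative exponent.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the maximal size of the greatest common divisor (GCD) sums
\begin{equation}\label{gcda}
\frac1N\sum_{k,\ell=1}^N\frac{(\gcd(n_k,n_\ell))^{2\alpha}}{(n_kn_\ell)^\alpha}
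\end{equation}
at the critical exponent $\alpha=1/2$. For this exponent, we let $\Gamma(N)$ be the supremum of \eqref{gcda} over all distinct positive integers $n_1,\dots,n_N$, and we let $\Gamma^*(N)$ be the supremum over distinct square-free positive integers. We will determine both quantities up to a factor $1+o(1)$.

The problem of bounding \eqref{gcda} goes back to Koksma's work on uniform distribution. G\'al \cite{G} showed that the maximal order for $\alpha=1$ is\footnote{We write $\log_2N=\log\log N$ and $\log_3N=\log\log\log N$, and $N$ is always large.} $(\log_2N)^2$, and the sharp constant in his theorem was found by Lewko and Radziwi{\l}{\l} \cite{LR}. Dyer and Harman \cite{DH} obtained the bound $\Gamma(N)\le\exp(c\log N/\log_2N)$. The main theorem of Aistleitner, Berkes, and Seip \cite{ABS} gives the right order of the logarithm of the supremum when $1/2<\alpha<1$, and at the critical exponent it gives
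$$
\Gamma(N)\le\exp\big(c\sqrt{\log N\log_2N}\big).
$$
Their bound for $0<\alpha<1/2$ was later improved by Bondarenko, Hilberdink, and Seip \cite{BHS}. The order of $\log\Gamma(N)$ was found by Bondarenko and Seip \cite{BS1,BS2}, who used their extremal example to exhibit large values of the Riemann zeta function on the critical line. The most precise estimates in the literature are due to de la Bret\`eche and Tenenbaum \cite{BT}:
\begin{equation}\label{BT}
\log\Gamma(N)\sim2\sqrt2\sqrt{\frac{\log N\log_3N}{\log_2N}},\qquad
\log\Gamma^*(N)\sim2\sqrt{\frac{\log N\log_3N}{\log_2N}}.
\end{equation}
These relations leave undetermined a factor that may exceed every power of $\log N$.

To state our result, we define, for a prime $p$ and $0<s<1$,
\begin{equation}\label{Cp}
C_p(s):=\sup_\mu\sum_{i,j\in\Z}p^{-|i-j|/2}(\mu_i\mu_j)^{(1+s)/2},
\end{equation}
where $\mu$ runs through the finitely supported probability vectors on $\Z$. This is the norm of convolution with $(p^{-|j|/2})_{j\in\Z}$ as a map from $\ell^{2/(1+s)}$ to $\ell^{2/(1-s)}$. If $\mu$ is required to be supported on $\{0,1\}$, we get instead
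$$
C_p^*(s):=\max_{0\le x\le1}\Big(x^{1+s}+(1-x)^{1+s}+2p^{-1/2}\big(x(1-x)\big)^{(1+s)/2}\Big).
$$

\begin{theorem}\label{main}
When $N\to\infty$, we have
$$
\Gamma(N)\sim\Big(\frac e\pi\Big)^2\inf_{0<s<1}sN^s\prod_pC_p(s)
\qquad\text{and}\qquad
\Gamma^*(N)\sim\sqrt2\,\Big(\frac e\pi\Big)^{3/2}\inf_{0<s<1}sN^s\prod_pC_p^*(s).
$$
\end{theorem}

The size of the Euler products is given by Lemma~\ref{euler} below. It shows that the relevant value of $s$ in the first formula is asymptotic to $(2\log_3N/(\log N\log_2N))^{1/2}$, and that Theorem~\ref{main} contains \eqref{BT} with a relative error $O(1/\log_3N)$. The theorem is confined to $\alpha=1/2$, and we make no attempt to obtain a rate of convergence in it.

The inequality $\Gamma(N)\le N^s\prod_pC_p(s)$ is easily proved by treating one prime at a time, as in the familiar tensorization of hypercontractive inequalities \cite{Be}. The substance of the theorem is the additional factor $(e/\pi)^2s$. It comes from very large primes, those with $\log p$ of order $1/s$. Roughly speaking, the sum over an extremal set is dominated by pairs of elements of comparable height. The GCD matrix of the large primes therefore enters only through its entries between elements of nearly equal height. The powers of the resulting matrix count flows on a complete graph, and these can be counted exactly with the help of the change of variables from Wilson's proof \cite{W} of Dyson's conjecture \cite{Dy}.

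Several ideas come from earlier work on GCD sums. We use the positive definiteness that follows from the Poisson integral formula of \cite{ABS}, and we use the complete sets of \cite{BS1}. The gain from letting each large prime occur both in numerators and in denominators was discovered in \cite{BT}. GCD sums over integers without small prime factors, to which we reduce the upper bound, have recently been studied for other purposes by Hauke-Treuer and Munsch \cite{HM}.

In Section~\ref{sect2}, we estimate the Euler products and state a theorem on the spectral norms of the matrices just described. Assuming that theorem, we prove the upper bound of Theorem~\ref{main} in Section~\ref{sect3} and the lower bound in Section~\ref{sect4}. The spectral norms are computed in Section~\ref{sect5}.

\section{The Euler product and averaged GCD matrices}\label{sect2}

The two formulas will be proved together. We set $\theta=2$ and $\Omega=\Z$ in the general case. We set $\theta=1$ and $\Omega=\{0,1\}$ in the square-free case, in which we also drop the asterisks. Writing $x!$ for the value of Euler's gamma function at $x+1$, we put
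$$
\kappa:=\frac\theta2,\qquad q:=\frac{(\kappa-1)!\,e^{1+\kappa}}{4\pi^2\kappa^\kappa}.
$$
In both cases, the constant in Theorem~\ref{main} is $4q$.

A multi-index is a finitely supported sequence $z=(z_p)$ with entries in $\Omega$; it represents the rational number $\prod_pp^{z_p}$. With $t_p:=p^{-1/2}$, we define
$$
K(z,z'):=\prod_pt_p^{|z_p-z_p'|},\qquad S(A):=\sum_{z,z'\in A}K(z,z').
$$
The kernel $K$ is positive definite \cite[Lemma 1]{ABS}. Clearing denominators does not change $S(A)$, and so $N\Gamma(N)$ is the supremum of $S(A)$ over all sets of $N$ multi-indices. Multiplying a set $A$ by $\lfloor N/|A|\rfloor$ different new primes, we also see that
\begin{equation}\label{copies}
\Gamma(N)\ge\Big(1-\frac{|A|}N\Big)\frac{S(A)}{|A|},\qquad 1\le|A|\le N.
\end{equation}

Unless otherwise stated, asymptotic notation refers to $s\to0$. The letter $c$ denotes positive constants, $\preceq$ denotes the order of quadratic forms, and $\widehat f(\tau)=\int f(x)e^{-\im\tau x}dx$. We set
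$$
\ve:=s^{1/20},\qquad v_p:=s\log p,\qquad\beta_p:=e^{v_p}-1.
$$
A prime is called \emph{small} if $v_p\le\ve$ and \emph{rough} otherwise. Both the maximum of $t_p$ and the sum of $t_p^3$ over the rough primes are smaller than any fixed power of $s$. By Mertens's theorem, sums of the form $\sum f(v_p)/p$ over rough primes may be compared with $\int f(v)\,dv/v$, and we will do so without comment.

We begin with the extremal problem \eqref{Cp}.

\begin{lemma}\label{local}
Let $0<s<1$. Suppose that $\mu$ maximizes the sum in \eqref{Cp} among the probability vectors on a finite interval of $\Omega$, and let $C$ be the maximum. Then $\mu$ is positive on that interval, and
$$
\nu(i,j):=C^{-1}t_p^{|i-j|}(\mu_i\mu_j)^{(1+s)/2}
$$
is a probability distribution with both marginals equal to $\mu$. With $I_i:=-\log\mu_i$ and absolute implied constants, we have
\begin{equation}\label{moments}
\sum_i\mu_iI_i\ll\sum_i\mu_iI_i^2\ll\frac1{ps^2},\qquad
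\sum_{i,j}\nu(i,j)(I_i-I_j)^2\ll\frac{\log p}{ps}.
\end{equation}
\end{lemma}

\begin{proof}
Write $t=t_p$ and $f_i=\mu_i^{(1+s)/2}$, and let $K_0$ be the matrix $(t^{|i-j|})$ with its diagonal deleted. Its row sums, and hence its norm, are at most $2t/(1-t)\le7t$. Since $(1+s)/2<1$, a maximizer has no zero entries. Lagrange's condition reads $f_i(f_i+(K_0f)_i)=C\mu_i$, which is the assertion about $\nu$. As $C\ge1$, it also gives
$$
(K_0f)_i\ge2\sqrt{\mu_i}\,\sinh(sI_i/2)\ge s\sqrt{\mu_i}\,I_i.
$$
Since $\|f\|_2\le1$, we get $\sum\mu_iI_i^2\le49t^2/s^2$. After a translation or reflection, we may assume that $\mu_0$ is the largest entry. Then $I_i\ge\log2$ for $i\ne0$, and hence
\begin{equation}\label{mode}
\mu_0I_0\le1-\mu_0\ll\sum_i\mu_iI_i^2\ll t^2/s^2.
\end{equation}
The first part of \eqref{moments} follows.

For the second part, we use that $\nu(i,j)\le t^{|i-j|}\sqrt{\mu_i\mu_j}$. The pairs with $|I_i-I_j|\le8\log p$ contribute at most $16(\log p)\langle K_0\sqrt\mu,I\sqrt\mu\rangle\ll(t^2/s)\log p$. For the other pairs,
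$$
\sqrt{\mu_i\mu_j}\,(I_i-I_j)^2=\max(\mu_i,\mu_j)\,e^{-|I_i-I_j|/2}(I_i-I_j)^2\ll(\mu_i+\mu_j)p^{-2},
$$
so that they contribute $O(p^{-2})$.
\end{proof}

\begin{lemma}\label{euler}
We have
$$
\log\prod_pC_p(s)=\frac{\theta\,(\log\log(1/s)+O(1))}{2s\log(1/s)}
\qquad\text{and}\qquad
\prod_{p\ \mathrm{rough}}C_p(s)\sim E:=\exp\Big(\sum_{p\ \mathrm{rough}}\frac\theta{p\beta_p}\Big).
$$
\end{lemma}

\begin{proof}
We keep the notation of the preceding proof. Since $f_0^2\le1-\sum_{i\ne0}\mu_i$, it follows from \eqref{mode} that
$$
C\le1-\sum_{i\ne0}f_i^2(\mu_i^{-s}-1)+2t\sum_{|i|=1}f_i+O(t^3/s^2).
$$
The last sum has at most $\theta$ terms, and $\mu_i\le1/(cps^2)$ for $i\ne0$. Completing the square, we get
\begin{equation}\label{Cup}
C_p(s)\le1+\frac{\theta t^2}{(cps^2)^s-1}+O(t^3/s^2)\qquad\text{if }cps^2>1.
\end{equation}
In the other direction, we place the mass $y=u^{2/(1+s)}\le1/2$ at each of the $\theta$ neighbors of $0$, and the remaining mass at $0$. As $y\le u^{2-2s}$, this gives
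\begin{equation}\label{Clow}
C_p(s)\ge1+\theta\Big(2tu-u^2\big((1+s)u^{-2s}-1\big)\Big)-8tu^{3-2s}.
\end{equation}

For a rough prime, set $v^\pm=(1\pm\sqrt s)v_p$ and $u=t/(e^{v^+}-1)$. Then $(cps^2)^s\ge e^{v^-}$ and $(1+s)u^{-2s}\le\exp(s+v_p+2sv^+)\le e^{v^+}$. Up to an error $O(t^3/s^2)$, the number $\log C_p(s)$ therefore lies between the two numbers $\theta t^2/(e^{v^\pm}-1)$. The sum of their differences over all rough primes is $O(\sqrt s/\ve)$, and the second assertion follows.

For the first assertion, put $\ell=\log(ps^2)$ and let $\ell_0$ be a large constant. Since $C_p(s)\le1+7t$, the primes with $\ell\le\ell_0$ contribute $O(1/(s\log(1/s)))$. For $\ell>\ell_0$, \eqref{Cup} gives
$$
\log C_p(s)\le\frac\theta{ps}\Big(\frac1\ell+O\Big(\frac{\log\ell}{\ell^2}\Big)\Big).
$$
If also $p\le s^{-4}$, then \eqref{Clow} with $u=t/(s\ell)$ gives the reverse inequality. We now sum over $p$ by Mertens's theorem, noting that the primes $p>s^{-4}$ contribute $O(1/(s\log(1/s)))$.
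\end{proof}

The next lemma is the only place where we need more than Mertens's estimates.

\begin{lemma}\label{cosine}
Let $\ve\le V\le1$ and $|\tau|\le s^{-3}$. Suppose that $\tilde v_p=\psi(v_p)+O(t_p)$, where $\psi(v)/v$ and $\psi'(v)$ lie in $[1/2,2]$ for $V\le v\le2V$. Then, for small $s$,
$$
\sum_{V<v_p\le2V}\frac{1-\cos\tau\tilde v_p}p\gg\min(1,\tau^2V^2).
$$
\end{lemma}

\begin{proof}
If $|\tau|V\le1/2$, then every numerator is $\gg\tau^2V^2$. Otherwise, we use the prime number theorem in the form $\sum_{p\le x}1/p=\log\log x+\mathrm{const}+O(e^{-c\sqrt{\log x}})$. Since $\log p\ge s^{-19/20}$, partial summation shows that our sum is $\int_V^{2V}(1-\cos\tau\psi(v))\,dv/v+o(1)$. The substitution $y=\tau\psi(v)$ shows that the integral is $\gg1$.
\end{proof}

We will see that rough primes need only occur with exponents $0,\pm1$. This leads to the following model. Let $\cI$ consist of $\theta$ labeled copies of each rough prime. An index $i$ in $\cI$ inherits the numbers $t_i,v_i,\beta_i$ from its prime. For finite subsets of $\cI$, we write
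$$
t^z:=\prod_{i\in z}t_i,\qquad\beta^z:=\prod_{i\in z}\beta_i,\qquad H(z):=\sum_{i\in z}v_i,\qquad K(z,z'):=t^{z\triangle z'},
$$
and we define $S(A)$ for families of such subsets as before. When $\theta=2$, the two copies of a prime stand for the exponents $1$ and $-1$. A subset that contains no two copies of the same prime is thus a multi-index, and the two meanings of $K$ agree.

For $i$ in $\cI$, we set
$$
T_i:=\frac1{\lambda_i}\begin{pmatrix}1&t_ie^{-v_i/2}\\ t_ie^{-v_i/2}&e^{-v_i}\end{pmatrix},
$$
where $\lambda_i>1$ is chosen so that the largest eigenvalue is $1$. The other eigenvalue lies in $(0,e^{-v_i})$. The leading eigenvector is $(1,u_i)$, and
\begin{equation}\label{lambda}
\lambda_i-1=\frac{t_i^2}{\lambda_ie^{v_i}-1}=\frac{t_i^2}{\beta_i}+O(t_i^3),\qquad
u_i=\frac{t_ie^{v_i/2}}{\lambda_ie^{v_i}-1}=\frac{t_ie^{v_i/2}}{\beta_i}(1+O(t_i)).
\end{equation}
Given a finite set $\cJ\subset\cI$, we consider the matrix $T=\bigotimes_{i\in\cJ}T_i$, indexed by the subsets of $\cJ$. We let $h$ be its positive unit eigenvector, and we regard $H$ as a diagonal matrix. Then
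\begin{equation}\label{KT}
K=\lambda_\cJ\,e^{H/2}Te^{H/2},\qquad
\lambda_\cJ:=\prod_{i\in\cJ}\lambda_i\sim E_\cJ:=\exp\Big(\sum_{i\in\cJ}\frac{t_i^2}{\beta_i}\Big).
\end{equation}
For an even continuous probability density $\gamma$ with $\widehat\gamma$ integrable, the \emph{averaged GCD matrix} is
\begin{equation}\label{Q}
Q_\cJ[\gamma]:=\Big(T(z,z')\,\gamma\big(H(z)-H(z')\big)\Big)_{z,z'\subset\cJ}
=\frac1{2\pi}\int\widehat\gamma(\tau)\,e^{\im\tau H}Te^{-\im\tau H}d\tau.
\end{equation}
It is positive semidefinite if $\widehat\gamma\ge0$. We will mainly take $\gamma$ to be the Poisson kernel
$$
P_\sigma(x):=\frac\sigma{\pi(x^2+\sigma^2)},\qquad\widehat{P_\sigma}(\tau)=e^{-\sigma|\tau|}.
$$

\begin{theorem}\label{spectral}
Let $\delta>0$. Suppose that $\sigma>0$ is sufficiently small in terms of $\delta$, that $a>0$ is sufficiently small in terms of $\delta$ and $\sigma$, and that $s$ is sufficiently small in terms of all three. Set $\cL:=\{i\in\cI:\ a<v_i\le1/a\}$ and $Q:=Q_\cL[P_\sigma]$. Then $\|Q\|\le q+\delta$. Moreover, there is a unit vector $g$ such that
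$$
\langle Qg,g\rangle\ge q-\delta\qquad\text{and}\qquad B^{-1}h\le g\le Bh,
$$
where $B$ does not depend on $s$.
\end{theorem}

The proof is postponed to Section~\ref{sect5}, which is independent of the next two sections.

\section{Proof of the upper bound via complete sets}\label{sect3}

In this section, we set
$$
H_0:=\ve^{-2},\qquad w:=s^{-1/2},\qquad\cB:=\{i\in\cI:\ v_i\le2\ve\},\qquad\cR:=\{i\in\cI:\ 2\ve<v_i\le H_0\}.
$$
The indices in $\cR$ will produce the factor $qs$, and those in $\cB$ will produce the factor $4$. All terms $o(1)$ depend only on $s$. In the first two lemmas, vectors and matrices are indexed by the subsets of $\cR$.

\begin{lemma}\label{window}
Let $Y$ be an interval of length $|Y|\ge\sqrt s$. If $f$ is a real vector supported on $\{z:\ H(z)\in Y\}$, then $\langle Tf,f\rangle\le(q+o(1))\,|Y|\,\|f\|^2$.
\end{lemma}

\begin{proof}
For a real unit vector $g$, let $\mathfrak m$ be the measure that places the mass $(T^{1/2}g)(z)^2$ at $H(z)$ for every $z$. Since $\langle T^{1/2}f,g\rangle^2\le\|f\|^2\mathfrak m(Y)$, it suffices to prove that $\mathfrak m(Y)\le(q+o(1))|Y|$.

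We first show that $\widehat{\mathfrak m}$ decays. With $U_i=\operatorname{diag}(1,e^{\im\tau v_i})$, we have
$$
|\widehat{\mathfrak m}(\tau)|\le\prod_{i\in\cR}\|T_i^{1/2}U_iT_i^{1/2}\|.
$$
Positive matrices satisfy $\|X_1^{1/2}X_2^{1/2}\|\le\frac12\|X_1+X_2\|$, because the block matrix $(X_j^{1/2}X_k^{1/2})_{j,k=1,2}$ has its spectrum in $[0,\|X_1+X_2\|]$. We apply this to $T_i$ and $U_iT_iU_i^*$. If $h_i$ is the leading unit eigenvector of $T_i$, then $T_i\preceq e^{-v_i}\Id+(1-e^{-v_i})h_ih_i^*$. By \eqref{lambda}, we therefore get
$$
\|T_i^{1/2}U_iT_i^{1/2}\|\le e^{-v_i}+(1-e^{-v_i})\frac{1+|\langle U_ih_i,h_i\rangle|}2\le1-c\,\frac{t_i^2}{\beta_i}(1-\cos\tau v_i).
$$
Now Lemma~\ref{cosine} with $V=\max(2\ve,1/|\tau|)$ yields
\begin{equation}\label{decay}
|\widehat{\mathfrak m}(\tau)|\le\exp\big(-c\min(|\tau|,1/\ve)\big),\qquad1\le|\tau|\le1/s.
\end{equation}

Next, fix $\delta,\sigma,a$ as in Theorem~\ref{spectral}. Since $T_i\preceq\Id$, it follows from \eqref{Q} that $Q_\cR[P_\sigma]\preceq Q_\cL[P_\sigma]\otimes\Id$, and so $\|Q_\cR[P_\sigma]\|\le q+\delta$. Let $\varphi_\sigma$ be the centered Gaussian density of variance $\sigma$, and put $\phi=\varphi_\sigma(\cdot-x)^{1/2}$ for a real $x$. For every vector $k$, Fourier inversion and the Cauchy--Schwarz inequality give
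$$
\|T^{1/2}\phi(H)k\|^2\le\Big(\frac1{2\pi}\int|\widehat\phi(\tau)|\,\|T^{1/2}e^{\im\tau H}k\|\,d\tau\Big)^2
\le\frac{\langle Q_\cR[P_\sigma]k,k\rangle}{2\pi}\int|\widehat\phi(\tau)|^2e^{\sigma|\tau|}d\tau.
$$
Here $|\widehat\phi|^2/(2\pi)$ is a Gaussian density of variance $1/(4\sigma)$. Passing to the adjoint, we obtain
$$
(\mathfrak m*\varphi_\sigma)(x)=\|\phi(H)T^{1/2}g\|^2\le(1+O(\sqrt\sigma))(q+\delta).
$$

Finally, Selberg's construction (see \cite{V}) provides a function $M\ge\one_Y$ with integral $|Y|+2\pi s$ and with $\widehat M$ supported on $[-1/s,1/s]$. Comparing $\mathfrak m$ with $\mathfrak m*\varphi_\sigma$ on the Fourier side, we find that
$$
\mathfrak m(Y)\le\int M\,d\mathfrak m\le(|Y|+2\pi s)\Big(\|\mathfrak m*\varphi_\sigma\|_\infty+\sigma\int_{-1/s}^{1/s}\tau^2|\widehat{\mathfrak m}(\tau)|\,d\tau\Big).
$$
The last integral is $O(1)$ by \eqref{decay}. The lemma follows, since $\delta$ and $\sigma$ may be taken arbitrarily small.
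\end{proof}

We now replace the hypothesis on the support by a hypothesis on the values.

\begin{lemma}\label{level}
Let $F\ge0$ be supported on $\{z:\ H(z)\le H_0\}$, and suppose that on its support $\log F^2$ takes values in an interval of length $w$. Then
$$
\langle KF,F\rangle\le(q+o(1))\,sw\,E_\cR\sum_ze^{H(z)}F(z)^2.
$$
\end{lemma}

\begin{proof}
On the support of $F$, define $\Theta(z):=2\log(F(z)/t^z)=\log F(z)^2+H(z)/s$. If $\Theta(z')\le\Theta(z)-s^{-1/4}$, then
$$
K(z,z')F(z)F(z')\le\exp(-s^{-1/4}/2)\,F(z)^2\,(t^{z'\setminus z})^2.
$$
Since $|z|\le H_0/\ve=s^{-3/20}$, the sum of the last factor over all $z'$ is at most $2^{|z|}\prod_{i\in\cR}(1+t_i^2)=\exp(O(s^{-3/20}))$. Hence the pairs with $|\Theta(z)-\Theta(z')|\ge s^{-1/4}$ contribute $o(s)\|F\|^2$ to $\langle KF,F\rangle$.

Cut the real line into intervals of length $s^{-1/3}$, with a uniformly random offset, and write $F=\sum_rF_r$ according to the interval that contains $\Theta(z)$. Each remaining pair is separated with probability at most $s^{1/12}$. For some offset, these pairs therefore contribute at most $(1+o(1))\sum_r\langle KF_r,F_r\rangle$. On the support of $F_r$, the function $H$ stays in an interval of length $s(w+s^{-1/3})$. We conclude by \eqref{KT} and Lemma~\ref{window}, applied to $e^{H/2}F_r$.
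\end{proof}

\begin{lemma}\label{weighted}
If $A$ is a family of subsets of $\cI$ on which $H\le H_0$, then
$$
S(A)\le(4q+o(1))\,sE\sum_{z\in A}e^{H(z)}.
$$
\end{lemma}

\begin{proof}
Every member of $A$ is contained in $\cB\cup\cR$. For $y\subset\cB$ and $z\subset\cR$, we set
$$
F_y(z):=\sum_xt^x,\qquad W_y(z):=\sum_x\beta^x,
$$
where $x$ runs through the subsets of $\cB\setminus y$ such that $x\cup y\cup z\in A$. We then have
\begin{equation}\label{FW}
S(A)\le\sum_y\langle KF_y,F_y\rangle,\qquad\sum_y\sum_{z\subset\cR}e^{H(z)}W_y(z)=\sum_{z\in A}e^{H(z)}.
\end{equation}
For the first relation, assign to each pair in $A$ its common part $y$ in $\cB$. The second holds because $1+\beta_i=e^{v_i}$.

We will compare $F=F_y(z)$ with $W=W_y(z)$. Put $D:=\prod_{i\in\cB}(1+t_i^2/\beta_i)$, so that $D\le E_\cB=e^{O(1/\ve)}$. Choose a random set $x\subset\cB$ with probability $D^{-1}(t^x)^2/\beta^x$, and let $X:=2\log(\beta^x/t^x)$. Then $F/D$ and $W/D$ are the integrals of $e^{X/2}$ and $e^X$ over the same event. The function $k(u):=\max(e^{u/2}-e^u,0)$ has integral $1$, and hence $\rho(\xi):=\E\,k(X-\xi)$ is a probability density. Since $e^{X/2}\le e^{X-\xi/2}+e^{\xi/2}k(X-\xi)$, we have
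\begin{equation}\label{legendre}
F\le e^{-\xi/2}W+D\rho(\xi)e^{\xi/2}\qquad\text{for every real }\xi.
\end{equation}

The indices $i$ belong to $x$ independently, with probabilities $\asymp t_i^2/\ve$. Lemma~\ref{cosine}, with $V=\ve$ and $\psi(v)=v+2s\log(e^v-1)$, gives
$$
|\E\,e^{\im\omega X}|\le\exp\big(-c\min(1/\ve,\ \ve\omega^2/s^2)\big),\qquad|\omega|\le s^{-2}.
$$
As $\widehat k(\omega)\ll(1+\omega^2)^{-1}$, Fourier inversion shows that $|\rho(\xi)-\rho(\xi')|\ll ws^2/\ve=s^{29/20}$ when $|\xi-\xi'|\le2w$. For the integers $j$ with $|j|\le3H_0/(sw)$, we set
$$
Y_j:=[jw,(j+1)w),\qquad\rho_j:=s^{5/4}+\frac1w\int_{Y_j}\rho.
$$
Then $\rho\le\rho_j$ at all points within distance $w$ of $Y_j$, and
\begin{equation}\label{rhosum}
w\sum_j\rho_j\le1+O(H_0s^{1/4})=1+o(1).
\end{equation}

Every term of $F$ is at least $e^{-H_0/(2s)}$, and $\sum_{x\subset\cB}(t^x)^2\ll1$. If $F\ne0$, it follows that $|\log F^2|\le H_0/s+O(1)$, so that $\log F^2$ lies in some $Y_j$. We define $\xi$ by $e^{\xi/2}=F/(2D\rho_j)$. Then $|\xi-\log F^2|\ll1/\ve=o(w)$, whence $\rho(\xi)\le\rho_j$, and \eqref{legendre} becomes
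\begin{equation}\label{four}
F^2\le4D\rho_jW.
\end{equation}
Let $F_{y,j}$ be the part of $F_y$ on which $\log F_y^2\in Y_j$. By the Cauchy--Schwarz inequality, Lemma~\ref{level}, \eqref{four}, and \eqref{rhosum},
$$
\langle KF_y,F_y\rangle\le\Big(\sum_j\rho_j\Big)\sum_j\frac{\langle KF_{y,j},F_{y,j}\rangle}{\rho_j}
\le(4q+o(1))\,sDE_\cR\sum_ze^{H(z)}W_y(z).
$$
It remains to insert this into \eqref{FW} and to note that $DE_\cR\le E$.
\end{proof}

The next lemma replaces the weight $e^{H(z)}$ by $|A|^s$. The compression and the counting argument in the first part of its proof are taken from \cite[Lemmas 1--3]{BS1}, which build on \cite{G}.

\begin{lemma}\label{rough}
If $A$ is a set of multi-indices supported on the rough primes and $\log|A|\le s^{-4}$, then
$$
S(A)\le(4q+o(1))\,sE\,|A|^{1+s}.
$$
\end{lemma}

\begin{proof}
\emph{Part 1}: We first prove the inequality for families $A$ of finite subsets of $\cI$. This settles the case $\theta=1$. We number $\cI$ as $1,2,\dots$ so that the corresponding primes $p_i$ are nondecreasing. Among the families of the same cardinality and with sum at least $S(A)$, we pass to one that minimizes $\sum_{z\in A}\sum_{i\in z}i$.

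This family is closed under taking subsets. Indeed, split it into fibers by fixing all coordinates except $i$, and replace every fiber $\{\{i\}\}$ by $\{\emptyset\}$. This does not decrease the sum of $K$ over any pair of fibers, so by minimality there is nothing to replace. Next, fix all coordinates except $i<j$, and replace every fiber $\{\emptyset,\{j\}\}$ by $\{\emptyset,\{i\}\}$. A nonempty fiber now has one of five shapes, and since $t_i\ge t_j$, a check of these shapes shows again that no sum over a pair of fibers decreases. Hence $A$ is also closed under replacing an element of $z$ by a smaller index not in $z$. Note that $|z|\le\log|A|/\log2\le2s^{-4}$ for every $z$ in $A$.

We will use twice that, for $\eta>0$,
\begin{equation}\label{diag}
\begin{pmatrix}1&t\\ t&1\end{pmatrix}\preceq\Big(1+\frac{t^2}\eta\Big)\begin{pmatrix}1&0\\0&1+\eta\end{pmatrix}.
\end{equation}
Let $i_0:=\lceil s^{10}e^{\ve/s}\rceil$, so that $\sum_{i\le i_0}t_i^2\le2s^{10}$. Applying \eqref{diag} with $\eta=s^5$ to each coordinate $i\le i_0$, we obtain
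\begin{equation}\label{fibers}
S(A)\le(1+o(1))\sum_{x\subset\{1,\dots,i_0\}}S(A_x),\qquad A_x:=\{z\subset\{i:\ i>i_0\}:\ x\cup z\in A\}.
\end{equation}
Suppose that $z=\{i_1,\dots,i_k\}$ is in $A_x$. By the closure properties, $A$ contains every set of distinct indices $j_1,\dots,j_k$ with $j_l\le i_l$ for all $l$. Therefore
$$
|A|\ge\frac1{k!}\prod_{i\in z}(i-k)\ge\prod_{i\in z}\frac i{2k}.
$$
For $i>i_0$, Chebyshev's estimate gives $p_i\ll s^{-10}i\log i$. Since $\log i\gg s^{-19/20}$, it follows that $\log(i/(2k))\ge(1-\sqrt s)\log p_i$. Thus
\begin{equation}\label{height}
(1-\sqrt s)H(z)\le s\log|A|,\qquad z\in A_x.
\end{equation}

Split $A_x$ into $A_x'$, where $H\le H_0$, and $A_x''$, where $H>H_0$. Lemma~\ref{weighted} and \eqref{height} give $S(A_x')\le(4q+o(1))sE|A|^s|A_x|$. Using \eqref{diag} with $\eta=e^{v_i/2}-1$, and then \eqref{height}, we get
$$
S(A_x'')\le e^{O(1/\ve)}\sum_{z\in A_x''}e^{H(z)/2}\le e^{O(1/\ve)-H_0/3}|A|^s|A_x|=o(s)|A|^s|A_x|.
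$$
By positive definiteness, $S(A_x)^{1/2}\le S(A_x')^{1/2}+S(A_x'')^{1/2}$. The required bound now follows from \eqref{fibers}.\vspace{2mm}

\noindent\emph{Part 2}: Let $\theta=2$. By the rearrangement theorem \cite[Theorem 371]{HLP}, the sum of $t^{|i-j|}$ over $i\in X$ and $j\in X'$ does not decrease if the finite sets $X,X'\subset\Z$ are replaced by the initial segments of $0,1,-1,2,-2,\dots$ with the same cardinalities. We apply this to the fibers of $A$, one prime at a time, until nothing changes. The resulting set is closed under replacing an entry by $0$. Hence each of its members has at most $2s^{-4}$ nonzero entries.

Let $K_p=(t^{|i-j|})_{i,j\in\Z}$, where $t=t_p$. Let $\widetilde K_p$ be obtained from it by deleting the off-diagonal entries with $\max(|i|,|j|)\ge2$. The deleted entries with $i,j\ne0$ have row sums $O(t)$, and for the others we use that $2t^{|j|}|f_0f_j|\le t^{2|j|-1}f_0^2+tf_j^2$. Thus $K_p\preceq\widetilde K_p+D_p$, where $D_p$ is diagonal, with the entry $ct^3$ at $0$ and the entry $ct$ elsewhere. We take the tensor product of these inequalities, and we then bound row $i$ of $\widetilde K_p+D_p$ entrywise by $1+D_p(i,i)$ times that of $\widetilde K_p$. In view of the bound on the number of nonzero entries, this gives
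$$
S(A)\le(1+o(1))\sum_{z,z'\in A}\prod_p\widetilde K_p(z_p,z_p').
$$
Only pairs with the same entries of modulus at least $2$ contribute. The sum therefore splits into classes, each of which gives the sum $S$ of a family of subsets of $\cI$. We apply Part 1 to each class and add the results.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{main}]
Let $s\le(\log N)^{-1/4}$. Suppose that $S(A)\le C|A|^{1+s}$ for all sets of at most $N$ multi-indices supported on a certain collection of primes. We adjoin one more prime $p$ and split a set $A$ into the parts $A_i$ on which $z_p=i$. By positive definiteness and \eqref{Cp},
$$
S(A)\le\sum_{i,j}t_p^{|i-j|}\big(S(A_i)S(A_j)\big)^{1/2}\le C\,C_p(s)\,|A|^{1+s}.
$$
Starting from Lemma~\ref{rough}, we adjoin the small primes in turn. By Lemma~\ref{euler}, we arrive at
$$
\Gamma(N)\le(4q+o(1))\,sN^s\prod_pC_p(s),\qquad N\to\infty,
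$$
uniformly for $s\le(\log N)^{-1/4}$. Larger values of $s$ do not affect the infimum. Indeed, they give at least $\exp((\log N)^{3/4})/\log N$, whereas $s=(\log N)^{-1/2}$ gives $\exp(O(\sqrt{\log N}))$.
\end{proof}

\section{Proof of the lower bound via a local limit theorem}\label{sect4}

Our example will consist of the most likely points of a suitable probability distribution. Let $\gamma_a$ be the even probability density defined by
$$
\widehat{\gamma_a}(\tau)=\exp\Big(-2\theta\int_0^a\frac{1-\cos\tau v}{v(e^v-1)}\,dv\Big).
$$
This function decays exponentially, and so $\gamma_a$ is bounded and uniformly continuous. Also, $0\le\widehat{\gamma_a}\le1$, and $\widehat{\gamma_a}\to1$ pointwise when $a\to0$. By \eqref{Q},
$$
Q_\cL[P_\sigma]\preceq Q_\cL[\gamma_a]+\Big(\frac1{2\pi}\int(1-\widehat{\gamma_a}(\tau))e^{-\sigma|\tau|}d\tau\Big)\Id.
$$
Given a small $\delta>0$, we may therefore fix $\sigma$ and then $a<\delta$ so that the vector $g$ of Theorem~\ref{spectral} satisfies
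\begin{equation}\label{goodg}
\langle Q_\cL[\gamma_a]g,g\rangle\ge q-2\delta
\end{equation}
for all small $s$. Implied constants in this section may depend on $\delta,\sigma,a$.

Let $\cS$ be the set of small primes, and let $\cM:=\{i\in\cI:\ v_i\le a\}$. For $p$ in $\cS$, we choose a maximizer as in Lemma~\ref{local} on the interval $\Omega\cap[0,pN)$, and we call the maximum $C_p'$. If $\Z$ is cut at random into intervals of length $pN$, then $i$ and $j$ are separated with probability at most $|i-j|/(pN)$. It follows that $C_p(s)\le C_p'+O(t_p/(pN))$. By Lemma~\ref{euler}, as $N\to\infty$ and $s\to0$,
\begin{equation}\label{Pi}
\Pi:=\lambda_{\cM\cup\cL}\prod_{p\in\cS}C_p'\ge(1-o(1))\exp\Big(-\theta\int_{1/a}^\infty\frac{dv}{v(e^v-1)}\Big)\prod_pC_p(s).
\end{equation}

A configuration $z=(z_\cS,z_\cM,z_\cL)$ consists of an exponent in $\Omega\cap[0,pN)$ for each small prime $p$, a subset of $\cM$, and a subset of $\cL$. We define a random pair $(z,z')$ of configurations with independent components. At a small prime, its law is the distribution $\nu$ of Lemma~\ref{local}. On each of $\cM$ and $\cL$, its law is $T(z,z')h(z)h(z')$, which has marginals $h^2$. We write the probability of $z$ as $e^{-I}$, where $I=I_\cS+I_\cM+I_\cL$, and a prime accent indicates evaluation at $z'$.

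On $\cM$, and likewise on $\cL$, we have
\begin{equation}\label{info}
I_\cM=\frac1s\sum_{i\in z_\cM}\tilde v_i+\sum_{i\in\cM}\log(1+u_i^2),\qquad\tilde v_i:=-2s\log u_i.
\end{equation}
By \eqref{lambda}, $\tilde v_i=(1-s)v_i+2s\log\beta_i+O(t_i)=v_i+O(s\log(1/s))$, and Lemma~\ref{cosine} applies to these numbers. An index $i$ belongs to both $z$ and $z'$ with probability $b_i\sim t_i^2/\beta_i^2$. It belongs to a prescribed one of them only with probability $d_i\sim t_i^2/\beta_i$. The mean $m$ and the variance $\varsigma^2$ of $I_\cM$ therefore satisfy
$$
m\asymp\frac1{s\ve},\qquad\varsigma^2\asymp\frac{\log(1/s)}{s^2}.
$$
Let $\varphi$ be the standard Gaussian density.

\begin{lemma}\label{llt}
Let $f$ be a fixed continuous function of compact support on $\R^2$. Uniformly for real $x$ and $x'$, we have
\begin{align*}
\frac\varsigma s\,\E f(I_\cM-x,I_\cM'-x')&=\varphi\Big(\frac{x-m}\varsigma\Big)\gamma_a\big(s(x'-x)\big)\iint f+o(1),\\
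\varsigma\,\E\big(e^{I_\cM-x}\one_{I_\cM\le x}\big)&\le\varphi\Big(\frac{x-m}\varsigma\Big)+o(1).
\end{align*}
\end{lemma}

\begin{proof}
We follow the usual Fourier method, cf.\ \cite{St}. Let $\chi(\xi,\tau)$ be the characteristic function of the pair $\big((I_\cM-m)/\varsigma,\ s(I_\cM'-I_\cM)\big)$, and write $\xi'=\xi/(s\varsigma)$. For fixed $\xi$ and $\tau$, we have $\xi'\to0$ and
$$
\log\chi=\sum_{i\in\cM}b_i\big(e^{\im\xi'\tilde v_i}-1-\im\xi'\tilde v_i\big)
+\sum_{i\in\cM}d_i\big(e^{\im\tau\tilde v_i}+e^{\im(\xi'-\tau)\tilde v_i}-2-\im\xi'\tilde v_i\big)+o(1).
$$
Here $\sum d_i\tilde v_i^2\ll1$ and $\sum b_i\tilde v_i^2=s^2\varsigma^2+O(1)$. Hence the first sum tends to $-\xi^2/2$, and the second equals $\sum d_i(2\cos\tau\tilde v_i-2)+o(1)$. Thus $\chi(\xi,\tau)\to e^{-\xi^2/2}\widehat{\gamma_a}(\tau)$.

We also have
$$
|\chi(\xi,\tau)|\le\exp\Big(-c\sum_{i\in\cM}b_i(1-\cos\xi'\tilde v_i)-c\sum_{i\in\cM}d_i(1-\cos\tau\tilde v_i)\Big).
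$$
Suppose that $|\xi'|,|\tau|\le s^{-2}$. If $|\xi'|\le\ve^{-1/2}$, then Lemma~\ref{cosine}, summed over dyadic values of $V$ between $\ve$ and $\sqrt\ve$, shows that the first sum is $\gg\xi'^2\log(1/s)\gg\xi^2$. For larger $\xi'$, the value $V=\ve$ shows that it is $\gg1/\ve$. If $|\tau|\ge2/a$, then the value $V=\max(\ve,1/|\tau|)$ shows that the second sum is $\gg\min(|\tau|,1/\ve)$. In this range, therefore,
$$
|\chi(\xi,\tau)|\ll e^{-c\xi^2-c|\tau|}+e^{-c/\ve},
$$
and the integral of the last term over the range is $o(1)$.

Fourier inversion and dominated convergence now give the first formula for every continuous integrable $f$ whose Fourier transform has compact support. They also give its one-dimensional analogue for $I_\cM$. A continuous function of compact support lies between two functions of this kind with arbitrarily close integrals. Likewise, $e^y\one_{y\le0}$ has majorants of this kind with integrals arbitrarily close to $1$. Both assertions follow.
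\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{main}]
Put $L=\log N$. We first show that $s$ in $[1/L,L^{-1/3}]$ and the maximizers at the small primes can be chosen so that
\begin{equation}\label{match}
\E I_\cS+m=L+O(1/s).
\end{equation}
By \eqref{moments}, the left-hand side lies between $m$ and $O(s^{-2}\log(1/s))$. Whatever the maximizers, it thus exceeds $L$ at $s=1/L$ and is less than $L$ at $s=L^{-1/3}$. Let $s$ be the supremum of the points of the interval at which it is at least $L$ for some choice of maximizers. A limit of maximizers is a maximizer. Moreover, in a sufficiently small neighborhood of $s$, at most two primes enter or leave $\cS$ or $\cM$, and they contribute $o(1)$. Passing to limits from the left and from the right, we obtain at the point $s$ one choice with value at least $L-1$ and one with value at most $L+1$. We move from one choice to the other by changing one prime at a time. By \eqref{moments} and the Cauchy--Schwarz inequality, each step changes the value by $O(1/s)$, and so \eqref{match} holds at some stage.

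It follows from \eqref{match}, \eqref{moments}, and independence that
\begin{equation}\label{tight}
\Xi:=\frac{L-I_\cS-m}\varsigma\quad\text{satisfies}\quad\E\,\Xi^2\ll1,\qquad\text{and}\qquad s^2\,\E(I_\cS-I_\cS')^2\ll\ve.
\end{equation}
In particular, $\E\varphi(\Xi)\gg1$.

We say that a configuration is good if $z_\cM\cup z_\cL$ has at most $\ve^{-3}$ elements and contains no two copies of the same prime. Good configurations are multi-indices. Since $\sum u_i^2\ll\ve^{-2}$, we have $\E\exp|z_\cM\cup z_\cL|\le\exp(O(\ve^{-2}))$. Also, $\sum u_i^4$ is smaller than any fixed power of $s$. Hence $z$ is good with probability $1-O(s^{10})$. For good $z$, \eqref{info} gives
\begin{equation}\label{HI}
H(z_\cM)=sI_\cM+o(1),\qquad H(z_\cL)=sI_\cL+o(1).
\end{equation}
We now set
$$
G:=\frac{g(z_\cL)}{h(z_\cL)},\qquad J:=I-2\log G,\qquad A:=\{z\text{ good}:\ J(z)\le L\}.
$$
Recall that $G\asymp1$ and $\E G^2=1$. By the definition of $\nu$, \eqref{KT}, and \eqref{HI}, good pairs satisfy
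$$
K(z,z')=(1+o(1))\,\Pi\,GG'e^{(1+s)(J+J')/2}\,{\mathbb P}(z,z').
$$
Fix a continuous function $f$ of compact support with $0\le f(y,y')\le e^{(y+y')/2}\one_{y,y'\le0}$ and $\iint f\ge4-\delta$. Then
\begin{align}
S(A)&\ge(1-o(1))\,\Pi N^{1+s}\Big(\E\big(GG'f(J-L,J'-L)\big)-O(s^{10})\Big),\label{SA}\\
|A|&\le\E\big(e^I\one_{J\le L}\big)=N\,\E\big(G^2e^{J-L}\one_{J\le L}\big).\label{sizeA}
\end{align}

We condition on the components in $\cS$ and $\cL$, and we apply Lemma~\ref{llt} with $x=L-I_\cS-I_\cL+2\log G$ and the corresponding $x'$. We have $\E I_\cL\ll1/s=o(\varsigma)$. Together with \eqref{tight} and \eqref{HI}, this shows that
$$
\frac{x-m}\varsigma-\Xi\to0\qquad\text{and}\qquad s(x'-x)-\big(H(z_\cL)-H(z_\cL')\big)\to0
$$
in probability. The variable $\Xi$ is independent of $(z_\cL,z_\cL')$, and
$$
\E\big(GG'\gamma_a(H(z_\cL)-H(z_\cL'))\big)=\langle Q_\cL[\gamma_a]g,g\rangle.
$$
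In view of \eqref{goodg}, the estimates \eqref{SA} and \eqref{sizeA} become
$$
S(A)\ge\big((4-\delta)(q-2\delta)-o(1)\big)\,\Pi N^{1+s}\,\frac s\varsigma\,\E\varphi(\Xi),\qquad
|A|\le(1+o(1))\,\frac N\varsigma\,\E\varphi(\Xi).
$$
Thus $|A|=o(N)$, and \eqref{copies} gives $\Gamma(N)\ge((4-\delta)(q-2\delta)-o(1))\,sN^s\,\Pi$. We insert \eqref{Pi}, replace $sN^s\prod_pC_p(s)$ by its infimum, and let first $N\to\infty$ and then $\delta\to0$.
\end{proof}

\section{Spectral norms of averaged GCD matrices and Dyson's integral}\label{sect5}

It remains to prove Theorem~\ref{spectral}. The value of $q$ comes from the following identity. It is an analogue of Dyson's circular integral \cite{Dy} in which the exponent is negative and the variables run along rays. The change of variables and its Jacobian are due to Wilson \cite{W}.

\begin{lemma}\label{dyson}
Let $n\ge2$, and put $\phi_j=2\pi j/n-\im y_j$ for $0\le j<n$, with $y_0=0$. For every $\kappa>0$,
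\begin{equation}\label{dysoneq}
\int_{\R^{n-1}}\prod_{0\le j<k<n}\Big(2\sin\frac{\phi_k-\phi_j}2\Big)^{-2\kappa}dy_1\cdots dy_{n-1}=\frac{((\kappa-1)!)^n}{(n-1)!\,(n\kappa-1)!}.
\end{equation}
Here the sines have positive real parts, and the powers are principal.
\end{lemma}

\begin{proof}
Set $a_j=e^{\im\phi_j}$ and $x_j=\prod_{k\ne j}a_j/(a_j-a_k)$. Lagrange interpolation gives $\sum_jx_j=1$. The integrand is $\prod_jx_j^\kappa$, where we use the branches of $\log x_j$ that equal $-\log n$ at $y=0$.

Let $y_0$ vary for a moment. The matrix $M=(\partial\log x_j/\partial y_k)$ has off-diagonal entries $a_k/(a_j-a_k)$ and zero row sums. It maps the vector $(a_j^r)_j$ to the vector with entries
$$
ra_j^r-\sum_{l=0}^{r-1}a_j^l\sum_ka_k^{r-l}.
$$
Its eigenvalues are therefore $0,1,\dots,n-1$. Its right and left kernels are spanned by $(1,\dots,1)$ and $(x_j)$, respectively, and so the principal minor that omits the index $0$ is $(n-1)!\,x_0$. Hence
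\begin{equation}\label{jacobian}
dx_1\wedge\dots\wedge dx_{n-1}=(n-1)!\,x_0x_1\cdots x_{n-1}\,dy_1\wedge\dots\wedge dy_{n-1}.
\end{equation}

For a vector $\boldsymbol\kappa=(\kappa_0,\dots,\kappa_{n-1})$ of positive numbers, put $D(\boldsymbol\kappa)=\int\prod_kx_k^{\kappa_k}dy$. The functions $x_k$ and the derivatives of $\log x_k$ are bounded, and $\prod_kx_k$ decays exponentially. For $j\ne0$, Stokes's theorem therefore shows that the form
$$
d\Big(\prod_kx_k^{\kappa_k}\bigwedge_{k\ne0,j}d\log x_k\Big)=\pm(\kappa_jx_0-\kappa_0x_j)\prod_kx_k^{\kappa_k-1}\,dx_1\wedge\dots\wedge dx_{n-1}
$$
has integral zero. By \eqref{jacobian}, this means that $\kappa_jD(\boldsymbol\kappa+e_0)=\kappa_0D(\boldsymbol\kappa+e_j)$, where the $e_j$ are the unit vectors. Since also $\sum_jD(\boldsymbol\kappa+e_j)=D(\boldsymbol\kappa)$, we get
$$
D(\boldsymbol\kappa+e_j)=\frac{\kappa_j}{\kappa_0+\dots+\kappa_{n-1}}\,D(\boldsymbol\kappa)
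$$
for all $j$. Thus the ratio of the two sides of \eqref{dysoneq} is a $1$-periodic function of $\kappa$. It suffices to show that it tends to $1$ when $\kappa\to\infty$.

The modulus of $\prod_jx_j$ has a strict global maximum at $y=0$. Since $\sum_{d=1}^{n-1}\cot(\pi d/n)=0$, we have there
$$
\sum_j\log x_j=-n\log n-\frac12\sum_{j<k}\frac{(y_k-y_j)^2}{2\sin^2(\pi(k-j)/n)}+O(|y|^3).
$$
The last sum is a circulant quadratic form with eigenvalues
$$
\sum_{d=1}^{n-1}\frac{\sin^2(\pi rd/n)}{\sin^2(\pi d/n)}=r(n-r),\qquad0\le r<n.
$$
Its restriction to $y_0=0$ has determinant $((n-1)!)^2/n$. By Laplace's method, the left-hand side of \eqref{dysoneq} is asymptotic to $n^{1/2-n\kappa}(2\pi/\kappa)^{(n-1)/2}/(n-1)!$. By Stirling's formula, so is the right-hand side.
\end{proof}

We return to $\kappa=\theta/2$ and give the integral a probabilistic meaning. Consider a Poisson process of points $(j,d,v)$, with $j\in\Z/n\Z$, $d\in\{1,2,\dots\}$, and $v>0$, whose intensity for each pair $(j,d)$ is $\theta e^{-dv}dv/v$. We think of a point as a flow of size $v$ from $j$ to $j+d$. The total flows $w_{j,d}$ are independent and have gamma distributions with shape $\theta$ and rate $d$. The net flow out of $j$ is
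$$
\Delta_j:=\sum_{d=1}^\infty(w_{j,d}-w_{j-d,d}).
$$
This is a series of independent centered terms with summable variances, and $\sum_j\Delta_j=0$. We set
$$
R_n:=\E\prod_{j\in\Z/n\Z}P_\sigma(\Delta_j).
$$

\begin{lemma}\label{flows}
For every $\sigma>0$, we have $\limsup_{n\to\infty}R_n^{1/n}\le q$. Moreover, $\liminf_{n\to\infty}R_n^{1/n}$ tends to $q$ when $\sigma\to0$.
\end{lemma}

\begin{proof}
By the product formula for the sine,
\begin{align*}
\E\exp\Big(\im\sum_j\tau_j\Delta_j\Big)&=\prod_{d=1}^\infty\prod_j\Big(1+\frac{\im(\tau_{j+d}-\tau_j)}d\Big)^{-\theta}\\
&=\prod_{0\le j<k<n}\Big(\frac{\sin(\pi(k-j)/n)}{\sin(\pi(k-j+\im\tau_k-\im\tau_j)/n)}\Big)^\theta.
\end{align*}
With $\tau_0=0$, this is an integrable function of the other variables. Hence $(\Delta_j)$ has a continuous density $\mathfrak p$ on the hyperplane $\sum_jy_j=0$, with respect to $dy_1\cdots dy_{n-1}$. Since $\prod_{j<k}2\sin(\pi(k-j)/n)=n^{n/2}$, Fourier inversion and Lemma~\ref{dyson} give
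$$
\mathfrak p(0)=n^{n\kappa}\Big(\frac n{4\pi^2}\Big)^{n-1}\frac{((\kappa-1)!)^n}{(n-1)!\,(n\kappa-1)!}.
$$
By Stirling's formula, $\mathfrak p(0)^{1/n}\to q$.

Gamma distributions of shape $\theta\ge1$ are log-concave, and this property is preserved by products, linear images, and weak limits \cite{Bo}. Thus $\mathfrak p$ is log-concave. It is also invariant under cyclic shifts, and the average of the shifts of any point of the hyperplane is $0$. It follows that $\mathfrak p\le\mathfrak p(0)$. Therefore $R_n\le P_\sigma(0)\mathfrak p(0)$, which proves the first assertion.

For the second, note that the density of $w_{j,1}$ at $w+\eta$ is at least $e^{-\eta}$ times its density at $w$, whenever $\eta\ge0$. Shifting each $w_{j,1}$ by $\eta_j\ge0$, we infer that
$$
\mathfrak p\big((\eta_j-\eta_{j-1})_j\big)\ge\mathfrak p(0)\exp\Big(-\sum_j\eta_j\Big).
$$
For fixed $\eta_0$, the substitution $y_j=\eta_j-\eta_{j-1}$ preserves volume. Averaging over $\eta_0$, we get
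$$
R_n\ge\mathfrak p(0)\,e^{-n\sqrt\sigma}\sigma^{-1/2}\int_{[0,\sqrt\sigma]^n}\prod_jP_\sigma(\eta_j-\eta_{j-1})\,d\eta.
$$
The integral is the trace of the $n$th power of the positive operator on $L^2(0,\sqrt\sigma)$ with kernel $P_\sigma(\eta-\eta')$. It is thus at least the $n$th power of the norm of this operator. Testing on a constant function, we see that the norm is at least $\int P_\sigma(x)\max(1-|x|/\sqrt\sigma,0)\,dx$, and this tends to $1$ when $\sigma\to0$.
\end{proof}

We now represent $\Z/n\Z$ by $1,\dots,n$ and retain only the points with $a<v\le1/a$ and $j+d\le n$. Let $\Delta_j'$ be the net flows of the retained points, and set $R_n':=\E\prod_jP_\sigma(\Delta_j')$.

\begin{lemma}\label{truncate}
For fixed $\sigma$, the quantity $\limsup_{n\to\infty}n^{-1}|\log(R_n'/R_n)|$ tends to $0$ when $a\to0$.
\end{lemma}

\begin{proof}
Write $\Delta=\Delta'+Y+Y^*$, where $Y$ comes from the points with $v\le a$ and $Y^*$ from the other discarded points. The three vectors are independent. Put
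$$
W:=\prod_j(1+|Y_j|/\sigma)^2,\qquad W^*:=\prod_j(1+|Y_j^*|/\sigma)^2.
$$
The ratio $P_\sigma(x+y)/P_\sigma(x)$ lies between the two numbers $(1+|y|/\sigma)^{\pm2}$. With Jensen's inequality, this gives $|\log(R_n'/R_n)|\le\log\E W+\log\E W^*$.

The variable $W^*$ is at most the product of $(1+v/\sigma)^4$ over the points involved. The discarded points with $a<v\le1/a$ have total intensity at most $\theta\sum_dd\int_a^\infty e^{-dv}dv/v=O_a(1)$. Hence
$$
\log\E W^*\le n\theta\int_{1/a}^\infty\frac{(1+v/\sigma)^4}{v(e^v-1)}\,dv+O_{a,\sigma}(1).
$$
For arbitrary signs $\epsilon_j=\pm1$, we have
$$
\log\E\exp\Big(\frac1{\sqrt a}\sum_j\epsilon_jY_j\Big)\le\theta\sum_d\int_0^a\sum_j\big(e^{v(\epsilon_j-\epsilon_{j+d})/\sqrt a}-1\big)e^{-dv}\frac{dv}v\ll\frac na\int_0^a\frac{v\,dv}{e^v-1}\le n,
$$
because the linear terms cancel in the sum over $j$. Summing over the signs, we get $\E\exp(\sum_j|Y_j|/\sqrt a)\le e^{O(n)}$. If $2\sqrt a\le\sigma$, then Jensen's inequality gives
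$$
\log\E W\le\log\E\exp\Big(\frac2\sigma\sum_j|Y_j|\Big)\ll\frac{n\sqrt a}\sigma.
$$
The lemma follows from the two estimates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{spectral}]
We may assume that $\delta<q$. By Lemmas~\ref{flows} and~\ref{truncate}, if $\sigma$ and then $a$ are small enough, all limit points of $(R_n')^{1/n}$ lie within $\delta/4$ of $q$. We fix such $\sigma$ and $a$.

Put $m_n:=Q^n(\emptyset,\emptyset)$. This is a sum over the paths $\emptyset=z_0,z_1,\dots,z_n=\emptyset$ of subsets of $\cL$. We encode a path by its runs. A run is a triple $(j,d,i)$, with $1\le j<j+d\le n$, such that $i$ belongs to $z_j,\dots,z_{j+d-1}$ but not to $z_{j-1}$ or $z_{j+d}$. The only constraint on a set of runs is that those with the same label $i$ have disjoint intervals $[j,j+d]$. If a run is viewed as a flow of size $v_i$ from $j$ to $j+d$, then $H(z_j)-H(z_{j-1})$ is the net flow out of $j$. By the definition of $T$,
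\begin{equation}\label{runs}
m_n=\lambda_\cL^{-n}\sum_{\text{sets of runs}}\ \prod_{(j,d,i)}t_i^2e^{-dv_i}\ \prod_{j=1}^nP_\sigma\big(H(z_j)-H(z_{j-1})\big).
\end{equation}
When $s\to0$, the measure with mass $t_i^2$ at $v_i$ for each $i$ in $\cL$ converges weakly to $\theta\,dv/v$ on $[a,1/a]$, and its largest atom tends to $0$. In particular,
$$
\log\lambda_\cL\to\omega:=\theta\int_a^{1/a}\frac{dv}{v(e^v-1)}.
$$
The total intensity of the retained points of our Poisson process is $\omega_n=n\omega+O_a(1)$.

For the upper bound, we cut $(a,1/a]$ into consecutive intervals $V_i$, ordered as the $v_i$, with $\int_{V_i}dv/v$ proportional to $t_i^2$. Then $\theta\int_{V_i}dv/v\sim t_i^2$ and $v-v_i=o(1)$ for $v$ in $V_i$, uniformly in $i$. Replacing the size $v_i$ of one run by a point of $V_i$ changes the last product in \eqref{runs} by a factor $1+o(1)$. We average over these points and drop the constraint on the runs. This gives
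$$
m_n\le\lambda_\cL^{-n}e^{\omega_n}\,\E\Big(e^{\eta Z}\prod_jP_\sigma(\Delta_j')\Big),
$$
where $Z$ is the sum of $d$ over the retained points, and $\eta=o(1)$ is positive and independent of $n$. We have $\log\E e^{aZ/2}=O_a(n)$. With $r=2\eta/a$, H\"older's inequality bounds the last expectation by
$$
\big(\E e^{aZ/2}\big)^rP_\sigma(0)^{nr}(R_n')^{1-r}.
$$
The matrix $Q$ is positive semidefinite and has positive entries, so $\|Q\|=\lim_{n\to\infty}m_n^{1/n}$ by the Perron--Frobenius theorem. Hence $\|Q\|\le q+\delta/4+o(1)$.

For the second assertion, we keep $n$ fixed and let $s\to0$ in \eqref{runs}. The sets in which a label is repeated contribute $o(1)$, and the sets of $k$ runs contribute $O(c^k/k!)$, uniformly in $s$. Weak convergence therefore gives $m_n\to e^{\omega_n-n\omega}R_n'$. We may thus fix an even number $n=2k$ such that $m_n^{1/n}\ge q-\delta/2$ for all small $s$. Let $\one_\emptyset$ be the unit vector supported at $\emptyset$, and set $g_0:=m_n^{-1/2}Q^k\one_\emptyset$. This is a unit vector. The numbers $m_n$ are the moments of a probability measure on $[0,\infty)$, and so
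$$
\langle Qg_0,g_0\rangle=\frac{m_{n+1}}{m_n}\ge m_n^{1/n}\ge q-\frac\delta2.
$$
Entrywise, we have $0\le Q\le P_\sigma(0)T$ and $\one_\emptyset\le h/h(\emptyset)$, where $h(\emptyset)^{-2}=\prod_{i\in\cL}(1+u_i^2)=O_a(1)$. Since $Th=h$, it follows that $0\le g_0\le B_0h$, with $B_0$ independent of $s$. We obtain the required vector $g$ by adding a small fixed positive multiple of $h$ to $g_0$ and normalizing.
\end{proof}

\end{document}
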